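# Nullity forces symmetry: Riemannian manifolds of finite volume with nullity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the structure of complete finite-volume Riemannian manifolds whose curvature tensor has nullity, with no assumption on conullity, curvature sign or symmetry. On a dense open part of the set of minimal nullity, the nullity is generated by commuting Killing fields and the metric has an explicit normal form. For analytic metrics these fields are global on the universal cover. We deduce that a closed manifold with positive nullity collapses with a lower curvature bound, and so has zero simplicial volume, if the nullity is constant or the metric is analytic. Metrics of the same form disprove Gromov's conjecture on compact curvature homogeneous manifolds in every dimension $n\ge4$.

## 1. Introduction

Let $(M^n,g)$ be connected and complete. The *nullity* of Chern and Kuiper [CK] is
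$$\nu_p=\{v\in T_pM: R(v,\cdot)=0\}.$$
Let $\mu=\min_p\dim\nu_p$, and let $\Omega$ be the open set where the minimum is attained. We assume $0<\mu<n$ and call $n-\mu$ the *conullity*. On $\Omega$, the distribution $\nu$ is integrable, with complete, flat, totally geodesic leaves [Ma].

The basic problem is to describe such manifolds, and to decide when $\nu$ is parallel, that is, tangent to a local flat factor. Completeness alone is too weak, since irreducible examples of conullity two abound (see [FZ]). The best results under global hypotheses were the following.

* Florit and Ziller [FZ] proved that $\nu$ is parallel on $\Omega$ if the volume is finite and the conullity is two.
* Guler and Zheng [GZ] proved the same for closed manifolds with $\sec\le0$.
* Di Scala, Olmos and Vittone [DOV1, DOV2] treated simply connected irreducible homogeneous spaces. There every nullity vector is the value of a transvection, and these transvections generate an abelian ideal.
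* There are closed locally homogeneous manifolds on which $\nu$ is not parallel [GG, DOV2].

The last item rules out a general splitting theorem. We show that the abelian symmetry of the homogeneous case is instead forced by finite volume alone.

### The models

A Killing field $X$ is a *transvection at $p$* if $(\nabla X)_p=0$. Call it a *nullity transvection at $p$* if also $X_p\in\nu_p$. Since $\nabla_x\nabla X=R(x,X)$, this holds exactly when $dX^\flat$ has zero 1-jet at $p$.

Take a Riemannian manifold $\Sigma$, a vector space $\mathfrak a$, a family $h=(h_s)_{s\in\Sigma}$ of inner products on $\mathfrak a$, and an $\mathfrak a$-valued 1-form $\alpha$ on $\Sigma$. On $\Sigma\times\mathfrak a$ put
$$g=g_\Sigma+h(dy+\alpha,\,dy+\alpha).\tag{1.1}$$
Each $X\in\mathfrak a$ is a Killing field, with
$$dX^\flat=dh(X,\cdot)\wedge(dy+\alpha)+h(X,d\alpha).\tag{1.2}$$
Hence the nullity over $s$ contains
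$$\mathfrak n_s=\{X\in\mathfrak a:\ dh(X,\cdot)\text{ and }h(X,d\alpha)\text{ have zero 1-jet at }s\}.\tag{1.3}$$
If $\Sigma$ is closed and every $\mathfrak n_s$ is nonzero, dividing by a lattice gives a closed manifold with nullity. The main theorem says that there is no other local mechanism.

### Results

**Theorem A.** *Suppose that $\Omega$ has finite volume, or that $M$ is homogeneous.*

1. *On $\Omega$ we have $\nabla_v(\nabla^kR)=0$ for all $v\in\nu$ and $k\ge0$.*
2. *There is a dense open set $U\subset\Omega$ with the following property. On the universal cover $\widetilde U_0$ of any component $U_0$ of $U$, every $v\in\nu_p$ is the value of a nullity transvection at $p$. As $p$ varies, these fields span an abelian Lie algebra $\mathfrak a$ of complete Killing fields, whose nonzero elements have no zeros. Consequently, near every point of $U$, the metric has the form (1.1) and its nullity is exactly (1.3).*
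3. *Either $\nu$ is parallel on $U_0$, or $\mu+2\le\dim\mathfrak a\le n-1$.*
4. *If $g$ is analytic, every nullity vector of the universal cover $\widetilde M$ lying over $\Omega$ is the value of a global nullity transvection. These fields span an abelian ideal in the Killing algebra of $\widetilde M$.*

Part (4) contains the homogeneous result quoted above. Part (a) of the next corollary contains the two splitting theorems, and extends that of Guler and Zheng to finite volume and to either sign.

**Corollary B.** *Suppose that $\Omega$ has finite volume.*

(a) *If the conullity is two, or if at no point of $\Omega$ the sectional curvature takes both signs, then $\nu$ is parallel on $\Omega$. The universal cover of each component of $\Omega$ then splits off $\mathbb R^\mu$.*

(b) *If the conullity is three, then near each point of $U$ either $\nu$ is parallel, or $g=dt^2+h_t$ for a curve of inner products $h_t$ on $\mathbb R^{n-1}$ with $\operatorname{rank}h_t'\le1$.*

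Theorem A gives no control on the number of components of $U$, or on the measure of $\Omega\setminus U$. Nevertheless there is a global topological consequence, even for smooth metrics.

**Theorem C.** *Let $M$ be closed with $\mu>0$. Suppose that $\dim\nu_p$ is constant, or that $g$ is analytic. Then $M$ has metrics with $\sec\ge-1$ and arbitrarily small volume. In particular its simplicial volume and its minimal volume entropy vanish.*

A metric is *curvature homogeneous with model $R_0$* if its curvature tensor is orthogonally equivalent to $R_0$ at every point. Gromov conjectured that, on a compact manifold, the metrics with a given model form a finite-dimensional space modulo diffeomorphisms. Noncompact infinite-dimensional families are known (see [TV, SW]), and the classical ones come from metrics with nullity. According to [VZ], the only known compact inhomogeneous curvature homogeneous manifolds were the isoparametric hypersurfaces of Ferus, Karcher and Münzner. Metrics of the form (1.1) with $\dim\Sigma=1$ disprove the conjecture.

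**Theorem D.** *For every $n\ge4$, the torus $\mathbb T^n$ carries a family of pairwise non-isometric smooth metrics, all modelled on the curvature tensor of one homogeneous space. The family is parametrized continuously by an infinite-dimensional convex set of functions.*

Section 7 gives four further examples:

* The second case of Corollary B(b) occurs on $\mathbb T^4$.
* Closed simply connected manifolds can have constant positive nullity.
* An irreducible homogeneous space with nullity can have nontrivial isotropy. This answers the question left open in [DOV1, DOV2].
* Theorem C fails for smooth metrics of variable nullity. The example also refutes the nonpositively curved case of [FZ, Conjecture 2].

We do not obtain two-sided curvature bounds in Theorem C, and we do not treat Gromov's conjecture in dimension three.

**Sources of ideas.** Recurrence along nullity geodesics was used in low conullity in [FZ, Br]. Here it is applied to all derivatives of the curvature, which brings Nomizu's theorem [No] into play. Step 3 of Section 3 adapts the argument for the ideal $\mathfrak u_{00}$ in [DOV2, §3]. The collapse is modelled on the shrinking of torus orbits [CG, PP], with iterated brackets on the frame bundle replacing a group action.

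## 2. Parallelism along the leaves

We use $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$. Sections 2 and 3 assume the hypothesis of Theorem A.

For $p\in\Omega$ and $v\in\nu_p$, let $A_vx$ be the $\nu^\perp$-component of $\nabla_xT$, where $T$ is a section of $\nu$ with $T(p)=v$. This is minus the usual splitting tensor. If $P$ is the orthogonal projection onto $\nu$, then $A_vx=(\nabla_xP)v$.

Call a tensor field $S$ on $\Omega$ *leafwise parallel* if $\nabla_vS=0$ for all $v\in\nu$. For example, $P$ is leafwise parallel. For such an $S$, the identity $R(v,x)=0$ gives
$$(\nabla_v\nabla S)(x)=\nabla^2_{x,v}S=-\nabla_{\nabla_xT}S=-(\nabla S)(A_vx).\tag{2.1}$$
Differentiating $R(T,\cdot)=0$ and using the second Bianchi identity gives
$$(\nabla_vR)(x,y)=-R(A_vx,y)-R(x,A_vy).\tag{2.2}$$

Identify the tangent spaces along $\gamma(t)=\exp(tv)$ by parallel transport. For $v'\in\nu_p$, equation (2.1) with $S=P$ gives
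$$\dot A_{v'}(t)=-A_{v'}(t)A_v(t).\tag{2.3}$$
Let $J$ solve $\dot J=A_v(t)J$ with $J(0)=I$. It is invertible for all $t$, and $\ddot J=0$ by (2.3). So $J(t)=I+tA_v$, where $A_v=A_v(0)$. Equations (2.1)–(2.3) integrate to
$$(\nabla S)_t(x)=(\nabla S)_0(J^{-1}x),\qquad R_t(x,y)=R_0(J^{-1}x,J^{-1}y),\qquad A_{v'}(t)=A_{v'}J^{-1}.\tag{2.4}$$

**Lemma 2.1.** *Every $A_v$ is nilpotent. In the finite-volume case, the geodesic flow preserves the natural finite measure on the unit disc bundle $D$ of $\nu|_\Omega$.*

*Proof.* The polynomial $q_p(v)=\det(I+A_v)$ on $\nu_p$ is positive. Nilpotency amounts to $q_p\equiv1$.

Suppose that the volume is finite. The generator of the geodesic flow on $D$ has divergence $\operatorname{tr}A_v$ at $v$. To see this, use an orthonormal frame $T_i$ of $\nu$ that is parallel at $p$ for the induced connection. In the fibre coordinates $s_i$, the generator is $\sum s_iT_i$ plus a vertical field vanishing over $p$, and $\operatorname{div}T_i=\operatorname{tr}A_{T_i}$ at $p$.

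The time-$t$ map therefore has Jacobian $\det J(t)=q(tv)$. It is a diffeomorphism of $D$, so
$$\int_Dq(tv)\,dv=\operatorname{vol}D\qquad\text{for all }t.$$
A nonconstant positive polynomial tends to $+\infty$. By Fatou's lemma, $q(tv)$ is constant in $t$ for almost every $v$. By continuity $q\equiv1$, and the flow preserves the measure.

Suppose that $M$ is homogeneous. By (2.4),
$$q_{\gamma(t)}(v')=q_p(tv+v')/q_p(tv).$$
So the top-degree part of $q_{\gamma(t)}$ is that of $q_p$ divided by $q_p(tv)$. These two parts have the same norm by homogeneity. Hence $q_p(tv)=1$. ∎

Put $\nu^1_p=\nu_p+\sum_{v\in\nu_p}\operatorname{im}A_v$.

**Proposition 2.2.** *Every $\nabla^kR$ is leafwise parallel, and*
$$R(w,w')=0\qquad\text{for all }w,w'\in\nu^1_p.\tag{2.5}$$

*Proof.* Let $Q$ be an isometry-invariant tensor field on $\Omega$ that is polynomial in $t$ along every nullity geodesic. We claim that $Q$ is leafwise parallel. In the homogeneous case this holds because $|Q|$ is constant. In the finite-volume case, Poincaré recurrence shows that $|Q|$ does not tend to infinity along $\exp(tv)$, for almost every $v\in D$. So $\nabla_vQ=0$ for almost every $v$, and hence for all $v$.

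By Lemma 2.1, $J(t)^{-1}$ is polynomial in $t$. By (2.4), the claim applies to $R$. It then applies inductively to $\nabla R,\nabla^2R,\dots$, and it also applies to $\nabla P$.

Now (2.3) gives $A_{v'}A_v=0$, and (2.2) gives $R(A_vx,y)=-R(x,A_vy)$. Thus
$$R(A_vx,A_{v'}y)=-R(x,A_vA_{v'}y)=0.\qquad∎$$

This proves Theorem A(1).

## 3. The abelian algebra

### Step 1. Vector fields on the frame bundle

Let $F\to M$ be the orthonormal frame bundle. Let $E_1,\dots,E_n$ be its standard horizontal fields, and $E_{n+1},\dots,E_m$ the fundamental fields of an orthonormal basis of $\mathfrak{so}(n)$. Let $\mathcal I\subset C^\infty(F)$ be the algebra generated by the constants and the components of all $\nabla^kR$. Then
$$E_a\mathcal I\subset\mathcal I,\qquad [E_a,E_b]=\sum_d c_{ab}^dE_d,\quad c_{ab}^d\in\mathcal I.$$

Define a symmetric endomorphism $L$ by $\langle Lx,x\rangle=|R(x,\cdot)|^2$. Its kernel is $\nu$. Let $\lambda_1,\dots,\lambda_{n-\mu}$ be its $n-\mu$ largest eigenvalues, and put
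$$\Pi=\prod_i(\lambda_i-L),\qquad f=\prod_i\lambda_i.$$
The remaining eigenvalues vanish, so $\Pi$ and $f$ are polynomials in $R$. On $\Omega$ we have $f>0$ and $\Pi=fP$. Off $\Omega$ both vanish.

For $1\le j\le n$ let $Y_j=\sum_{i\le n}\Pi_{ij}E_i$. For a word $I=(a_1,\dots,a_k;j)$, of length $|I|=k$, let
$$Y_I=[E_{a_1},[\dots,[E_{a_k},Y_j]\dots]].$$
Proposition 2.2 gives $Y_j\mathcal I=0$. By induction on $|I|$,
$$Y_I\mathcal I=0,\qquad Y_I=\sum_a y_I^aE_a\quad\text{with } y_I^a\in\mathcal I.\tag{3.1}$$

Let $Y$ be a finite linear combination of the $Y_I$ with constant coefficients. By (3.1), its components are constant along its own integral curves. The metric on $F$ making the $E_a$ orthonormal is complete, so $Y$ is complete. Its flow preserves every function in $\mathcal I$.

### Step 2. The set $U$ and its Killing fields

For a frame $u$ at $p$, identify $T_uF$ with $T_pM\oplus\mathfrak{so}(T_pM)$ in the standard way. The lift $\hat X$ of a Killing field then has value $(X_p,(\nabla X)_p)$, which we call the *jet* of $X$ at $p$. For $p\in\Omega$ define
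$$K_p=\bigcap_{\varphi\in\mathcal I}\ker d\varphi_u,\qquad \mathcal A_p=\operatorname{span}\{Y_I(u)\}\subset K_p,$$
$$\mathcal U_p=\bigcap_{v\in\nu_p}\ker A_v,\qquad \mathcal E_p=\{(z,B)\in K_p:B\nu_p^1=0\}.$$
These spaces do not depend on the frame $u$.

Let $U\subset\Omega$ be the set of points near which six dimensions are constant: those of $K$, $\mathcal A$, the projection of $\mathcal A$ to $TM$, $\nu^1$, $\mathcal U$ and $\mathcal E$. The first five are semicontinuous. The last is semicontinuous wherever the others are constant. So $U$ is open and dense in $\Omega$, and all six spaces form smooth bundles over each component $U_0$.

The six dimensions are determined by the values at $u$ of the functions in $\mathcal I$. Hence the flows of Step 1 preserve $F|_U$, and therefore also $F|_{U_0}$.

We use two results of Nomizu [No].

* **(N1)** On a simply connected manifold with $\dim K_p$ constant, taking jets is an isomorphism from the Killing algebra onto $K_p$, for every $p$.
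* **(N2)** On a simply connected analytic Riemannian manifold, a Killing field on a connected open set extends globally.

The reason for (N1) is that $D_{E_a}Y=[E_a,Y]$ defines a connection on $K$ with curvature $-\sum_d(Yc^d_{ab})E_d=0$. Its local parallel sections are the lifts of Killing fields.

From now on work on $\widetilde U_0$, with Killing algebra $\mathfrak g$. The vectors $Y_j(u)$ span $\nu_p\oplus0$, so $\nu_p\oplus 0\subset K_p$. By (N1), every $v\in\nu_p$ is the value of a nullity transvection at $p$. Let $\mathfrak n_p\subset\mathfrak g$ be the space of these fields, and put $\mathfrak a=\sum_p\mathfrak n_p$.

By (N1), a section of $K$ over the frame bundle is the same as a $\mathfrak g$-valued function. Since $[E_a,\hat X]=0$ for $X\in\mathfrak g$, bracketing with $E_a$ differentiates this function. The constant-rank bundle $\mathcal A$ is closed under this operation, so it corresponds to a fixed subspace of $\mathfrak g$. That subspace contains every $\mathfrak n_p$. It is also spanned by the derivatives, at any one point, of functions with values in the spaces $\mathfrak n_q$. Therefore
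$$\mathcal A_p=\{\text{jets at $p$ of elements of }\mathfrak a\},\qquad \mathfrak a=\sum_{q\in O}\mathfrak n_q\quad\text{for every nonempty open }O.\tag{3.2}$$

We shall differentiate smooth families $q\mapsto Z^q\in\mathfrak g$. Let $(z(q),B(q))$ be the jet of $Z^q$ at $q$. Let $Z'\in\mathfrak g$ be the derivative of the family in a direction $x\in T_pM$. By the Leibniz rule and $\nabla_x\nabla Z=R(x,Z)$, the jet of $Z'$ at $p$ is
$$z'=\nabla_xz-Bx,\qquad B'=\nabla_xB-R(x,z).\tag{3.3}$$

### Step 3. The algebra $\mathfrak a$ is abelian

Let $\mathfrak e_p=\{Z\in\mathfrak g:(\nabla Z)_p\,\nu^1_p=0\}$. This is a smooth family of subspaces of constant dimension. We claim that it does not depend on $p$.

It suffices to take a local family with $Z^q\in\mathfrak e_q$ and show that $Z'\in\mathfrak e_p$. For a section $W$ of $\nu^1$ we have $BW\equiv0$, so (3.3) gives
$$B'W=-B\nabla_xW-R(x,z)W.\tag{3.4}$$

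(i) If $T$ is a section of $\nu$, then $\nabla_xT\in\nu^1$ and $R(x,z)T=0$. So $B'\nu_p=0$.

(ii) For $w=W(p)$ and $w'\in\nu^1_p$, equations (3.4) and (2.5) give
$$\langle B'w,w'\rangle=\langle\nabla_xW,Bw'\rangle-\langle R(w,w')x,z\rangle=0.$$
So $B'\nu^1_p\perp\nu^1_p$.

(iii) The Killing field $Z'$ preserves $\nu$ and $\nu^1$. By (i),
$$\nabla_{z'}T=[Z',T]_p+B'T\in\nu_p$$
for every section $T$ of $\nu$. This says that $z'\in\mathcal U_p$. Extend $z'$ to a section $V$ of $\mathcal U$. Then $\nabla_VT$ is a section of $\nu$, so for every vector field $X$,
$$\nabla_V\nabla_XT=\nabla_X\nabla_VT+\nabla_{[V,X]}T\in\nu^1.$$
The fields $T$ and $\nabla_XT$ span $\nu^1$, and thus $\nabla_{z'}W\in\nu^1_p$. It follows that
$$B'w=\nabla_{z'}W-[Z',W]_p\in\nu^1_p.$$

By (ii) and (iii), $B'\nu^1_p=0$. This proves the claim.

Write $\mathfrak e=\mathfrak e_p$. Since $\mathfrak n_q\subset\mathfrak e_q$ for all $q$, we have $\mathfrak a\subset\mathfrak e$. Let $X\in\mathfrak n_p$ and $Z\in\mathfrak e$ have jets $(v,0)$ and $(z,B)$ at $p$. Then, at $p$,
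$$[X,Z]=Bv=0,\qquad \nabla_y[X,Z]=R(y,z)v-R(y,v)z=0.$$
Hence $[X,Z]=0$, and $\mathfrak a$ is abelian.

### Step 4. Proof of part (2)

*Completeness.* Let $X\in\mathfrak a$ and let $u$ be a frame. By (3.2), $\hat X(u)=Y(u)$ for a constant linear combination $Y$ of the $Y_I$. By Steps 1 and 2, $Y$ is complete on the frame bundle of $\widetilde U_0$. The field $\hat X$ annihilates $\mathcal I$ and commutes with the $E_a$, so it commutes with $Y$. Hence $\hat X=Y$ along the whole $Y$-orbit of $u$. So $X$ is complete.

*Zeros.* Suppose that $X\in\mathfrak a$ has jet $(0,B)$ at $p$. The spaces $\mathfrak a\cdot q=\{Z_q:Z\in\mathfrak a\}$ have constant dimension. So there is a smooth local family $Z^q\in\mathfrak a$ with $Z^p=X$ and with $Z^q$ vanishing at $q$. By (3.3), $\operatorname{im}B\subset\mathfrak a\cdot p$. Commutativity gives $B(\mathfrak a\cdot p)=0$. Thus $B^2=0$. As $B$ is skew, $B=0$ and $X=0$.

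*Normal form.* A basis of $\mathfrak a$ consists of commuting, pointwise independent Killing fields. In local coordinates that straighten these fields, $g$ has the form (1.1). Every nullity vector is the value of a nullity transvection in $\mathfrak a$, so the nullity equals (1.3).

### Step 5. Proof of part (3)

Apply (3.3) to the family with jets $(T,0)$, where $T$ is a section of $\nu$. Its derivative lies in $\mathfrak a$ and has jet $(\nabla_xT,0)$. So every $w\in\nu^1_p$ is the value of a transvection at $p$ belonging to $\mathfrak a$.

Apply (3.3) again, to the family with jets $(W,0)$, where $W$ is a section of $\nu^1$. Its derivative lies in $\mathfrak a\subset\mathfrak e$ and has jet $(\nabla_xW,-R(x,W))$. Hence
$$\nabla_xW\in\mathfrak a\cdot p,\qquad R(x,w)w'=0\quad\text{for } w,w'\in\nu^1_p.\tag{3.5}$$

If $\nu^1=\nu$, then $\nu$ is parallel. Otherwise $\nu^1$ is not parallel. Indeed, if it were, (2.5) would make it a flat local factor, which lies in $\nu$. So (3.5) gives
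$$\dim\mathfrak a\ge\dim\nu^1+1\ge\mu+2.$$
Finally, $\dim\mathfrak a=n$ would make (1.1) flat, contrary to $\mu<n$.

### Step 6. Proof of part (4)

Identify a small ball $O\subset\widetilde U_0$ with a ball in $\widetilde M$. By (N2), $\mathfrak a|_O$ extends to an abelian algebra of Killing fields on $\widetilde M$, with basis $X_1,\dots,X_k$. The lifts $\hat X_i$ are independent at every frame.

The analytic identity $Y_j\wedge\hat X_1\wedge\dots\wedge\hat X_k=0$ holds over $O$, and therefore everywhere. So every nullity vector over $\Omega$ is the value of a nullity transvection in this algebra. By (3.2), these transvections span the algebra. It is therefore invariant under all isometries of $\widetilde M$, and is an ideal. This completes the proof of Theorem A. ∎

The following consequence holds on the whole frame bundle, even for smooth metrics.

**Proposition 3.1.** *For all words $I$ and $J$, we have $[Y_I,Y_J]=0$ on $F$.*

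*Proof.* Over $\widetilde U_0$, write $Y_I=\sum_i\eta_I^i\hat X_i$ for a basis $X_i$ of $\mathfrak a$. Each $\hat X_l$ commutes with $Y_I$ and with every $\hat X_i$, so $\hat X_l\eta^i_I=0$. Thus $[Y_I,Y_J]=0$ over $U$. Over the interior of $M\setminus\Omega$, all the $Y_I$ vanish. The union of these two open sets is dense in $M$. ∎

## 4. Proof of Corollary B

(a) In conullity two, the inequality $\mu+2\le n-1$ is false. So $\nu$ is parallel on $U$ by Theorem A(3).

Under the sign hypothesis, let $p\in U$ and $w\in\nu^1_p$. For each $x$, the quadratic form $y\mapsto\langle R(y,x)x,y\rangle$ is semidefinite, and it vanishes at $w$ by (3.5). Hence $R(w,x)x=0$ for all $x$. So $\langle R(w,x)y,z\rangle$ is totally skew in $x,y,z$, and it vanishes by the first Bianchi identity. Thus $\nu^1=\nu$ on $U$.

In both cases $\nu$ is parallel on $\Omega$ by continuity. If a connected open subset of a complete manifold carries a parallel distribution with complete flat leaves, its universal cover splits off the corresponding Euclidean factor [FZ, §2].

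(b) If $\nu$ is not parallel on $U_0$, then $\dim\mathfrak a=n-1$. So $\Sigma$ is an interval, and a change of $y$ removes $\alpha$. By Step 5 and (1.2), $\dim\ker h'_t\ge\dim\nu^1\ge n-2$. ∎

## 5. Proof of Theorem C

We need a version of O'Neill's formula [ON] for redundant frames.

**Lemma 5.1.** *Let $V_1,\dots,V_l$ be vector fields that span every tangent space of a manifold $F$. Suppose that $[V_a,V_b]=\sum_d\gamma_{ab}^dV_d$, with $\gamma_{ab}^d=-\gamma_{ba}^d$, and that all the functions $\gamma_{ab}^d$ and $V_e\gamma_{ab}^d$ are bounded by $\Lambda$. Then the metric dual to $\sum_a V_a\otimes V_a$ has $\sec\ge-C(l,\Lambda)$.*

*Proof.* Let $\mathbb E=F\times\mathbb R^l$, with orthonormal frame $e_a$, and define $\rho:\mathbb E\to TF$ by $\rho(e_a)=V_a$. Then $\rho$ maps $(\ker\rho)^\perp$ isometrically onto $TF$.

Let sections of $\mathbb E$ act on functions through $\rho$. Extend $[e_a,e_b]=\sum_d\gamma^d_{ab}e_d$ to all sections by the Leibniz rule. Then $\rho[s,t]=[\rho s,\rho t]$. We shall not need the Jacobi identity.

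The Koszul formula defines a metric, torsion-free derivative $\nabla^{\mathbb E}_st$. Its Christoffel symbols are linear combinations of the $\gamma_{ab}^d$. Its curvature $R^{\mathbb E}$ is tensorial because $\rho$ preserves brackets, and $|R^{\mathbb E}|\le C(l,\Lambda)$.

Identify vector fields $X,Y$ on $F$ with sections of $(\ker\rho)^\perp$. If $\kappa$ is a section of $\ker\rho$, then $\kappa$ annihilates functions and $[\kappa,X]\in\ker\rho$. Let $\beta$ be the $\ker\rho$-component of $[X,Y]$. The Koszul formula gives
$$\nabla^{\mathbb E}_XY=\nabla_XY+\tfrac12\beta,\qquad \langle\nabla^{\mathbb E}_\kappa Y,X\rangle=\langle\nabla^{\mathbb E}_Y\kappa,X\rangle=\tfrac12\langle\kappa,\beta\rangle.$$
Substituting these in the definition of curvature yields
$$\langle R(X,Y)Y,X\rangle=\langle R^{\mathbb E}(X,Y)Y,X\rangle+\tfrac34|\beta|^2.\qquad∎$$

*Proof of Theorem C.* The flat case follows by scaling, so assume $\mu<n$.

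First, $\int_Mf^{-\delta}<\infty$ for some $\delta\in(0,1]$. If the nullity is constant, this holds because $f>0$. If $g$ is analytic, then $f$ is a nonzero analytic function. By Weierstrass preparation it is locally a unit times a monic polynomial of some degree $d$ in one coordinate. So $f^{-\delta}$ is locally integrable for $\delta<1/d$, and compactness gives the assertion.

Fix an integer $N$ with $\delta(N+1)>n$. For $0<\varepsilon\le1$, consider the finite family of vector fields on $F$
$$V_a=\varepsilon E_a,\qquad V_I=\varepsilon^{|I|-N}Y_I\quad(|I|\le N).$$
By Proposition 3.1 and (3.1), their brackets are
$$[V_a,V_b]=\sum_d\varepsilon c^d_{ab}V_d,\qquad [V_I,V_J]=0,\qquad [V_a,V_I]=\begin{cases}V_{aI},&|I|<N,\\ \sum_d y^d_{aI}V_d,&|I|=N.\end{cases}$$
Up to a factor $\varepsilon$, the structure functions belong to a fixed finite subset of $\mathcal I$. The $V_I$ annihilate them, and $F$ is compact. So Lemma 5.1 applies with $l$ and $\Lambda$ independent of $\varepsilon$. It gives metrics $\hat g_\varepsilon$ on $F$ with $\sec\ge-C$.

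The group $O(n)$ transforms the $E_a$ among themselves by constant orthogonal matrices, and likewise the $Y_j$. The same is then true of the $Y_I$ of each length. So $\hat g_\varepsilon$ is $O(n)$-invariant and descends to a metric $g_\varepsilon$ on $M$. By O'Neill's formula, $\sec(g_\varepsilon)\ge-C$.

The dual metric of $g_\varepsilon$ is the push-forward of that of $\hat g_\varepsilon$. Keeping only the terms $V_a$ and the words of length zero, we get, in a $g$-orthonormal frame,
$$g_\varepsilon^{-1}\ \ge\ \varepsilon^2I+\varepsilon^{-2N}\Pi^2.$$
Since $\Pi=fP$ on $\Omega$ and $\mu\ge1\ge\delta$,
$$\operatorname{vol}(g_\varepsilon)\le\varepsilon^{-n}\int_M\bigl(1+\varepsilon^{-2N-2}f^2\bigr)^{-\mu/2}\le\varepsilon^{\delta(N+1)-n}\int_Mf^{-\delta}\ \longrightarrow\ 0.$$
A fixed rescaling gives $\sec\ge-1$.

Under this curvature bound, the simplicial volume is at most $c_n\operatorname{vol}$ by Gromov's inequality [Gr]. The volume entropy is at most $n-1$ by Bishop's inequality. So the simplicial volume and the minimal volume entropy vanish. ∎

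## 6. Proof of Theorem D

Let $g=dt^2+h_t$, where $h_t$ is a curve of inner products on $\mathbb R^{n-1}$. The slices $t=\text{const}$ are flat, with parallel second fundamental form $\frac12h'_t$. By the Gauss equation, the curvature components tangent to a slice depend only on the shape operator. By the Codazzi equation, those with exactly one entry $\partial_t$ vanish. The remaining ones are
$$\langle R(\cdot,\partial_t)\partial_t,\cdot\rangle=-\tfrac12h''+\tfrac14h'h^{-1}h'.\tag{6.1}$$

**The local metrics.** Let $n=4$. For $z\in\mathbb R$ put
$$H_z=\begin{pmatrix}1&-z&-2\\ z&1&0\\ 2&0&-2\end{pmatrix}=S+W_z,$$
where $S=\operatorname{diag}(1,1,-2)$ and $W_z$ is skew. Given a smooth function $z(t)$, solve $G'=H_{z(t)}G$ with $G(0)=I$, and set $h=G^{\mathsf T}G$.

The columns $e_1,e_2,e_3$ of $G^{-1}$ are an orthonormal frame of the slices. We have
$$h'=2G^{\mathsf T}SG,\qquad h''=2G^{\mathsf T}(2S^2+[S,W_z])G.$$
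So in this frame the shape operator is $S$, and (6.1) equals $-S^2-[S,W_z]$.

The part of $W_z$ containing $z$ commutes with $S$. Hence the curvature tensor in the frame $\partial_t,e_1,e_2,e_3$ is a constant tensor $R_0$, *independent of the function $z$*. For constant $z$, the metric is left-invariant on a group $\mathbb R^3\rtimes\mathbb R$. So $R_0$ is the curvature tensor of a homogeneous space.

**Closing up.** For constants $\tau$ and $c$, the matrix $\tau H_c$ has characteristic polynomial
$$x^3+\tau^2(1+c^2)\,x-2\tau^3(1-c^2).$$
Let $\tau_0=\pi/(2\sqrt2)$. At $(\tau,c)=(\tau_0,1)$, the matrix $\exp(\tau H_c)$ has the distinct eigenvalues $1,\pm i$. At that point the map
$$(\tau,c)\mapsto\bigl(\tau^2(1+c^2),\,2\tau^3(1-c^2)\bigr)$$
has Jacobian determinant $-16\tau_0^4\ne0$. Therefore the map sending $(\tau,c)$ to the two free coefficients of the characteristic polynomial of $\exp(\tau H_c)\in SL_3(\mathbb R)$ is a local diffeomorphism there.

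Let $\mathcal Z$ be the set of smooth functions $\zeta$ that are positive on $(\tau_0/3,2\tau_0/3)$, vanish elsewhere, and satisfy $\sup\zeta<\eta$. This set is convex and infinite-dimensional. Take $z=c+\zeta$. For small $\eta$, the implicit function theorem gives $(\tau,c)$ near $(\tau_0,1)$, depending continuously on $\zeta$, such that $G(\tau)$ has characteristic polynomial $(x-1)(x^2+1)$. In particular $G(\tau)^4=I$.

Extend $z|_{[0,\tau]}$ periodically. The extension is smooth, and $G(t+\tau)=G(t)G(\tau)$. So $G$ has period $4\tau$. We obtain a metric $g_\zeta$ with model $R_0$ on
$$(\mathbb R/4\tau\mathbb Z)\times(\mathbb R^3/\mathbb Z^3)\cong\mathbb T^4.$$

**The metrics are distinct.** Since $\operatorname{tr}S=0$, the Ricci tensor is $-[S,W_z]$ on the slices and $-\operatorname{tr}S^2$ on $\partial_t$. Thus
$$\operatorname{Ric}=6\,(e^1\otimes e^3+e^3\otimes e^1-dt^2).$$
Its kernel is spanned by $e_2$, so the metric determines $\pm e_2$. We have
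$$\nabla_{e_i}e_2=-\delta_{i2}\,\partial_t,\qquad\nabla_{\partial_t}e_2=z\,e_1.$$
So the metric on the universal cover determines the field $\partial_t=-\nabla_{e_2}e_2$ and the function $z^2=|\nabla e_2|^2-1$. It therefore determines the positive function $z(t)$ up to translation. This in turn determines $c=\min z$ and $\zeta\in\mathcal Z$.

For $n>4$, multiply by a fixed flat torus. The four-dimensional factor has no Euclidean factor, because $e_2$ is not parallel. By uniqueness of the de Rham decomposition, the products are again pairwise non-isometric. ∎

## 7. Examples

### 7.1. Conullity three on $\mathbb T^4$

Let $\xi_t=(1,\cos t,\sin t)$, viewed as a covector, and for small $\varepsilon>0$ put
$$h_t=I+\varepsilon\int_0^t\cos(3s)\,\xi_s\otimes\xi_s\,ds.$$
This is $2\pi$-periodic, so $dt^2+h_t$ is an analytic metric on $\mathbb T^4$.

The vector $X_t=(1,-\cos t,-\sin t)$ is annihilated by $\xi_t$ and $\xi'_t$, hence by $h'_t$ and $h_t''$. By (1.3) it lies in the nullity. Where $\cos3t\ne0$, the form (6.1) has rank two, so the nullity is exactly $\mathbb RX_t$. It is not parallel, since $\nabla_{\partial_t}X_t=X'_t\notin\mathbb RX_t$.

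So the conullity bound in Corollary B(a) is optimal. The example also shows that the local splitting statement for four-manifolds in [Br, §3.1] does not hold as stated.

### 7.2. Closed simply connected examples

Take $h$ constant in (1.1), let $\dim\Sigma\ge2$, and put $\omega_X=h(X,d\alpha)$.

**Lemma 7.1.** *Suppose that $X\mapsto j^1_s\omega_X$ maps $\mathfrak a$ onto the 1-jets of closed 2-forms at $s$. Then the nullity over $s$ is exactly the kernel $\mathfrak n_s$ of this map.*

*Proof.* Let a nullity vector $v$ project to $x\in T_s\Sigma$. If $x\ne0$, choose $Z\in\mathfrak a$ with $\omega_Z(s)=0$ and $\nabla_x\omega_Z\ne0$. By (1.2), $\nabla_v\,dZ^\flat\neq0$. This contradicts $\nabla_v\nabla Z=R(v,Z)=0$.

So $v$ is the value of some $X\in\mathfrak a$. As $|X|$ is constant, Bochner's formula gives $|\nabla X|^2=\operatorname{Ric}(X,X)$, which vanishes at the base point of $v$. Thus $X\in\mathfrak n_s$. ∎

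Let $\Sigma$ be a closed, simply connected, analytic Riemannian 4-manifold with $b_2=k\ge30$. Choose closed analytic forms $\omega_1,\dots,\omega_k$ representing a basis of $H^2(\Sigma;\mathbb Z)$.

The 1-jets of closed 2-forms at a point form a space of dimension $26$. The $26\times k$ matrices of rank less than $26$ have codimension $k-25>4$. By parametric transversality, after adding analytic exact forms, the jets of the $\omega_i$ span at every point.

The principal $\mathbb T^k$-bundle with these curvature forms is closed and simply connected. By Lemma 7.1, its connection metric has constant nullity $k-26$. In contrast, compact simply connected *homogeneous* spaces have no nullity [DOV1].

### 7.3. Nontrivial isotropy

Let $\Sigma=S^2$, and let $\mathfrak a\cong\mathbb R^5$ be the spherical harmonics of degree two, with an invariant inner product $h$. Define $\alpha$ by $h(X,\alpha)=*dX$, where $X$ is regarded as a function on $S^2$. Then $\omega_X=-6X\,\mathrm{area}$.

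The group $\mathfrak a\rtimes SO(3)$ acts effectively, transitively and isometrically on $S^2\times\mathfrak a$, with isotropy $SO(2)$. By Lemma 7.1, the nullity over $s$ is the plane of harmonics with zero 1-jet at $s$. The isotropy acts irreducibly on this plane. These planes span $\mathfrak a$, so they are not constant, and $\nu$ is not parallel by (3.3).

We check that the space is irreducible. A Euclidean factor would give an isotropy-invariant subspace of $\nu$. It would then equal $\nu$, which is not parallel. So there is no such factor. Irreducibility of the isotropy action also shows that $\nu$ is tangent to a single de Rham factor. The nullity transvections, and hence all of $\mathfrak a$, are tangent to that factor. A complementary factor would have dimension at least two, so its tangent bundle would be the horizontal distribution. But that distribution is not integrable, since $d\alpha\ne0$.

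### 7.4. Variable nullity on a hyperbolic manifold

The sphere $S^3$ has a Euclidean orbifold structure with cone angle $\pi$ along the Borromean rings. It also has a hyperbolic one with cone angle $\pi/2$ [Th, Ch. 13]. By Selberg's lemma, the latter orbifold is covered by a closed hyperbolic manifold $M$, with branching index $4$ along the rings.

Pull back the *Euclidean* metric to $M$. It is flat away from a link. Near each component of the link it is $dr^2+4r^2d\theta^2+ds^2$, with $\theta\in\mathbb R/2\pi\mathbb Z$, modulo a screw motion.

For small $r_0>0$, let $\varphi$ be a convex smoothing of $\max(r+r_0,2r)$ on $[-r_0,\infty)$, changed only near $r=r_0$. Replace the metric near the link by $dr^2+\varphi(r)^2d\theta^2+ds^2$. The result is a smooth metric on $M$ with $\sec\le0$ that is everywhere locally the product of a surface and a line.

So $M$ has positive nullity at every point, and it has positive simplicial volume. Thus Theorem C fails if both of its alternative hypotheses are dropped.

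Florit and Ziller conjectured that a compact manifold of conullity at most two, with nonnegative or nonpositive scalar curvature, is a geometric graph manifold [FZ, Conjecture 2]. The universal cover of a closed nonpositively curved geometric graph 3-manifold contains a flat plane. Here $\widetilde M$ is quasi-isometric to $\mathbb H^3$ and contains none. So the nonpositive case of that conjecture is false.

## References

Statement numbers refer to the arXiv versions where these are given.

[Br] T. Brooks, *Non-negative curvature and conullity of the curvature tensor*, arXiv:1903.07582.

[CG] J. Cheeger, M. Gromov, *Collapsing Riemannian manifolds while keeping their curvature bounded I*, J. Differential Geom. 23 (1986).

[CK] S.-S. Chern, N. Kuiper, *Some theorems on the isometric imbedding of compact Riemann manifolds in Euclidean space*, Ann. of Math. 56 (1952).

[DOV1] A. J. Di Scala, C. Olmos, F. Vittone, *Homogeneous Riemannian manifolds with non-trivial nullity*, arXiv:1802.02642.

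[DOV2] A. J. Di Scala, C. Olmos, F. Vittone, *The structure of homogeneous Riemannian manifolds with nullity*, arXiv:2207.01746.

[FZ] L. Florit, W. Ziller, *Manifolds with conullity at most two as graph manifolds*, Ann. Sci. Éc. Norm. Supér. 53 (2020); arXiv:1611.06572.

[GG] C. Gorodski, F. Guimarães, *The κ-nullity of Riemannian manifolds and their splitting tensors*, arXiv:2204.04551.

[Gr] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982).

[GZ] D. Guler, F. Zheng, *On nonpositively curved compact Riemannian manifolds with degenerate Ricci tensor*, Trans. Amer. Math. Soc. 363 (2011), 1265–1285.

[Ma] R. Maltz, *The nullity spaces of curvature-like tensors*, J. Differential Geom. 7 (1972).

[No] K. Nomizu, *On local and global existence of Killing vector fields*, Ann. of Math. 72 (1960).

[ON] B. O'Neill, *The fundamental equations of a submersion*, Michigan Math. J. 13 (1966).

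[PP] G. Paternain, J. Petean, *Minimal entropy and collapsing with curvature bounded from below*, Invent. Math. 151 (2003).

[SW] B. Schmidt, J. Wolfson, *Complete curvature homogeneous metrics on $SL_2(\mathbb R)$*, Pacific J. Math. 273 (2015).

[Th] W. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes.

[TV] F. Tricerri, L. Vanhecke, *Curvature homogeneous Riemannian manifolds*, Ann. Sci. Éc. Norm. Supér. 22 (1989).

[VZ] L. Verdiani, W. Ziller, *Curvature homogeneous manifolds in dimension 4*, arXiv:2006.11294.
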